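\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}\newcommand{\ka}{\kappa}\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\s}{\sigma}
\newcommand{\ph}{\varphi}\newcommand{\vt}{\vartheta}\newcommand{\pa}{\partial}
\newcommand{\mM}{\mathcal M}\newcommand{\mG}{\mathcal G}
\newcommand{\hI}{\widehat I}\newcommand{\cc}{\mathbf c}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Finite lifespan for small solutions of the Kirchhoff equation}
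\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\emph{Abstract}.
We construct smooth solutions of the unforced Kirchhoff equation
\[
\pa_{tt}u-\Delta u\Big(1+\int|\nabla u|^2\Big)=0
\]
on flat tori of dimension $d\ge2$ that start arbitrarily close to zero and blow up in finite time.
On a Baire generic torus the data are small in all Sobolev norms at once, and their lifespan is at
most their size to the power $-4-o(1)$. On almost every torus the data are small in
$H^s\times H^{s-1}$ for $s<1+d/2$, and on the square torus for $s<2$. In each case this includes the
space $H^{3/2}\times H^{1/2}$ of the local theory. Energy travels along a dyadic sequence of
frequencies through the quintic resonances of the equation. It is driven by homoclinic oscillations
of pairs of nearly equal frequencies.
\end{small}

\begin{footnotesize}\tableofcontents\end{footnotesize}

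\section{Introduction}

This paper deals with the Cauchy problem for the Kirchhoff equation
\begin{equation}\label{K}
\pa_{tt}u-\Delta u\Big(1+\int_{\mathbb T_\Lambda}|\nabla u|^2\,dx\Big)=0
\end{equation}
on the flat torus $\mathbb T_\Lambda$ whose Fourier frequencies form the lattice
$\Lambda\subset\R^d$. The problem is locally wellposed in $H^{3/2}\times H^{1/2}$
(Dickey \cite{Di}, Arosio--Panizzi \cite{AP}), and analytic data give global solutions
(Bernstein \cite{Be}). Global existence in Sobolev class on compact domains is a long-standing
question; see \cite{HM} for a recent account. Baldi and Haus \cite{BH3} single out the case of small
$C^\infty$ data.

For small data the known results point towards stability. On the square torus, all sufficiently
regular data of size $\mu$ have lifespan at least of order $\mu^{-4}$ \cite{BH1}. The quintic normal
form contains resonant terms that do move energy between frequencies \cite{BH2}, but under a
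nonresonance condition on the data the lifespan is at least of order $\mu^{-6}$ \cite{BH3}.
In dimension one, Liu and Xiang \cite{LX} reach every power of $1/\mu$ for most data.
The chaotic solutions of Baldi, Giuliani, Guardia and Haus \cite{BGGH} have Sobolev norms that
oscillate slightly. In the opposite direction, Ghisi and Gobbino \cite{GG1}, \cite{GG2} obtain
blow-up for an equation with an external force and a specially designed nonlinearity.

Here we prove that arbitrarily small smooth solutions of \eqref{K} itself can blow up. The terms
responsible are exactly the quintic terms that are averaged out in \cite{BH3}.

\subsection{Main result}

All functions are real and have zero average. Let $\|u(t)\|_s$ be the norm of
$(u(t),\pa_tu(t))$ in the homogeneous space $H^s\times H^{s-1}$. We say that a solution
\emph{blows up at time} $T<\infty$ if it is $C^\infty$ on $[0,T)\times\mathbb T_\Lambda$ and
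\[
\lim_{t\to T}\|u(t)\|_s=\infty\qquad\forall s>1 .
\]
The norm with $s=1$ is bounded by the energy. We write lattices as $\Lambda=B\Z^d$; genericity and
measure refer to $B\in GL_d(\R)$.

\begin{theorem}\label{main}
Let $d\ge2$. In each of the following cases, equation \eqref{K} has a sequence of solutions $u_j$,
blowing up at finite times $T_j$, such that $\|u_j(0)\|_s\to0$ for all $s$ in the stated range.
\begin{itemize}
\item[(i)] For all $\Lambda$ in a dense $G_\delta$ set: all $s\ge1$. Thus the data tend to zero in
$C^\infty$. Moreover $T_j\le\|u_j(0)\|_s^{-4-o(1)}$ for each $s$.
\item[(ii)] For Lebesgue almost every $\Lambda$: $1\le s<1+d/2$.
\item[(iii)] For $\Lambda=\Z^d$: $1\le s<2$.
\end{itemize}
\end{theorem}

By (i), on a generic torus no smallness assumption in Sobolev norms gives global existence. The
exponent $4$ in (i) is the same as in the lower bound of \cite{BH1} for the square torus. For
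$d\ge4$, case (ii) includes the regularity $H^{5/2}\times H^{3/2}$ used in \cite{BH3}. Case (iii)
includes every regularity below the space $H^2\times H^1$ used in \cite{BH1}. We do not settle the
case of the square torus with $s\ge2$, nor the small data problem in dimension one.

The lattice enters only through the set $\Gamma:=\{|\xi|:\xi\in\Lambda,\ \xi\ne0\}$, and
Theorem \ref{main} follows from a quantitative statement.

\begin{theorem}\label{quant}
There is a universal constant $M$, and for every $\beta>0$ there is $\e_*>0$, with the following
property. Let $\ka>0$ and $0<\e\le\e_*$. Assume that, for all integers $0\le n\le10\log(1/\e)$,
\begin{equation}\label{dens}
\text{$\Gamma$ meets every subinterval of $[2^n\ka,\,2^n\ka(1+M\e)]$ of length $2^n\ka\e/20$.}
\end{equation}
Then \eqref{K} has a solution that blows up at a time $T\le\ka^{-1}\e^{-2-\beta}$ and satisfies
\begin{equation}\label{size}
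\|u(0)\|_s^2\le C_s\,\ka^{2s-2}\e\qquad\forall s\ge1,
\end{equation}
where $C_s$ depends only on $s$.
\end{theorem}

\subsection{Density condition}

The next three remarks verify \eqref{dens} and so deduce Theorem \ref{main} from
Theorem \ref{quant}.

\begin{remark}(\emph{Generic tori}).
Let $U_j$ be the set of $B$ for which \eqref{dens} holds with some $\ka\ge2$ and $\e\le\ka^{-j}$.
Fix a rational invertible matrix $B_0$. Take finitely many rational unit vectors $e_i$ whose squared
second coordinates $y_i$ are $(100M)^{-1}$-dense in $[0,1]$. Take an integer $\ka\ge2$ with
$\ka e_i\in B_0\Z^d$ for all $i$, and let $\Pi$ be the projection on the second axis. If $B$ is
within $\e^2$ of $(\mathrm{Id}+M\e\Pi)B_0$, then $B\Z^d$ contains vectors of length
$\ka(1+M\e y_i+O(\e^2))$ and all their multiples. Hence $B\in U_j$ for all small $\e$, and the
interior of $U_j$ is dense.

For $B\in\bigcap_jU_j$ apply Theorem \ref{quant} to the pairs $(\ka_j,\e_j)$, with $\beta_j\to0$
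slowly. Then $\|u_j(0)\|_s\le\e_j^{1/2-o(1)}$ and $T_j\le\e_j^{-2-o(1)}$, which gives (i).
\end{remark}

\begin{remark}(\emph{Almost all tori}).
For $d\ge2$, a Haar random unimodular lattice misses a given measurable set of volume $V$ with
probability at most $C_d/V$ \cite[Theorem 2.2]{AM}. Let $\ka=2^j$ and $\e=j^2\ka^{-d}$. Divide each
interval in \eqref{dens} into pieces of length $2^n\ka\e/40$. The corresponding spherical shells have
volume at least $c\,2^{nd}j^2$, so \eqref{dens} fails with probability $O(j^{-2})$. By
Borel--Cantelli, it holds almost surely for all large $j$. It is also invariant under a common
dilation of $\Lambda$ and $\ka$. Now \eqref{size} gives (ii).
\end{remark}

\begin{remark}(\emph{The square torus}).
Let $\ka$ be a large integer, $\e=C_0\ka^{-2}$ and $N=2^n\ka$. In $[N,N(1+M\e)]$ the numbers
$\sqrt{N^2+j^2}$, $j\in\Z$, have gaps $O(\sqrt{MC_0}/\ka)$. For $C_0$ large this is less than
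$\ka\e/20$. Thus \eqref{dens} holds and $\|u(0)\|_s^2=O(\ka^{2s-4})$, which gives (iii).
\end{remark}

\subsection{Strategy of the proof}

In each octave we use a \emph{main mode} of frequency $k_m\approx2^m\ka$ and a \emph{partner} of
slightly larger frequency $l_m$. The quintic terms couple $k_m$ with $k_{m+1}$. We detune this
resonance, so that by itself it causes only a small oscillation, as in \cite{BH3}.

A main mode that carries energy is unstable in the direction of its partner, and the cubic terms
have an explicit homoclinic orbit. An excursion along this orbit spoils the averaging. It moves a
fraction of order $\e$ of the energy between neighbouring octaves, with a sign that depends on its
timing. At stage $n$ we use many excursions of the partner $l_n$ to move almost all the energy of
$k_{n-1}$ to $k_{n+1}$. Then $l_{n+1}$ takes over. The durations of the stages are summable.

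Three points need care. First, the amplitudes of the future modes must initially decay faster than
any power, so the rescaled stages get longer and longer. Averaging with a fixed small parameter would
eventually fail. We therefore leave a little energy behind at each stage, so that the small parameter
tends slowly to zero. Second, this trail of energy acts back on the excursions. We use it to keep the
active modes in balance. Third, the timing of infinitely many excursions has to be encoded in the
initial values of the partners. We do this with nested holomorphic families of solutions.

Drift by repeated homoclinic excursions is Arnold's mechanism \cite{Ar}; see \cite{GLS} for a general
form. Iterating a transfer on geometric time scales to produce blow-up is the plan proposed, with
forcing, in \cite{GG1}. Liouville tori were used for norm growth in NLS by Giuliani and Guardia
\cite{GiGu}. The quartic correctors in the Appendix are close relatives of the conservation laws of
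the Kirchhoff--Pohozaev equation \cite{BM}, \cite{CKV}. The proof of Theorem \ref{quant} does not use
results from these papers.

\section{Effective equations on dyadic frequencies}

\textbf{Notation.} The constants in $\lesssim$, $\asymp$, $O(\cdot)$ are universal, and $o(1)$ refers
to $\e\to0$, uniformly in the stage. We use a large universal constant $D$, fixed in
Lemma \ref{choice}, and put $M:=4D$. Implicit constants may depend on $D$ unless we say otherwise. A
small universal $\gamma\le1/12$ is fixed in Proposition \ref{cycle}. We assume $\beta\le\gamma/4$ and
prove Theorem \ref{quant} with $3\beta$ in place of $\beta$. The increment of $X$ over a time
interval is $[X]$.

\subsection{Variables and scales}

For each $k\in\Gamma$ fix a real normalized eigenfunction $\phi_k$ with $-\Delta\phi_k=k^2\phi_k$.
For $u=\sum u_k\phi_k$, equation \eqref{K} reads $u_k''+c^2k^2u_k=0$, where $c^2=1+\sum k^2u_k^2$.
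Set
\[
d\theta=c\,dt,\qquad \rho=c^3,\qquad
w_k=x_k+iy_k=\tfrac12\sqrt k\,\big(\sqrt c\,ku_k+iu_k'/\sqrt c\big).
\]
In the time $\theta$ the equation becomes
\begin{equation}\label{sys}
\dot w_k=-ikw_k+b\bar w_k,\qquad \dot\rho=6J,\qquad b=J/\rho,\qquad J=\sum_k\Im w_k^2 .
\end{equation}
Conversely, \eqref{sys} preserves the constraint
\begin{equation}\label{constr}
c^3-c=4\sum_kx_k^2/k,
\end{equation}
and its real solutions satisfying \eqref{constr} give solutions of \eqref{K}.

We also allow $x_k,y_k,\rho$ to be complex. Then $\bar w_k$ means $x_k-iy_k$, and $\Re$, $\Im$ and
$|w_k|^2=w_k\bar w_k$ are read as polynomial expressions. In estimates, $|w_k|$ is the Hermitian norm
of $(x_k,y_k)$.

Starting from $L_0:=\log(1/\e)$, define
\[
\delta_n:=(n+1)L_n^{-7},\quad L_{n+1}:=L_n+\delta_n,\quad \e_n:=e^{-L_n},\quad
\ka_n:=2^n\ka,\quad A_n:=\ka_n\e_n .
\]
Since $8(n+1)\le L_{n+1}^8-L_n^8\le16(n+1)$, one has
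\begin{equation}\label{scales}
n+1\le L_n^4,\qquad \delta_n\le L_n^{-3},\qquad L_n\lesssim L_0+n^{1/4},\qquad
\e_m/\e_n=1+o(1)\ \text{ for }|m-n|\le20L_n .
\end{equation}
In particular $\ka_n\e_n^j$ grows at each step by a factor at least $3/2$, for $0\le j\le4$.

Let $\chi_m$ be the sequence $1,-1,\sqrt2,-\sqrt2$, repeated with period $4$. Choose
$k_m,l_m\in\Gamma$ with
\begin{equation}\label{freq}
|k_m-\ka_m-D(2+\chi_m)A_m|\le A_m,\qquad \Delta_m:=l_m-k_m\in[A_m/10,A_m/5].
\end{equation}
For $m\le10L_0$ this is possible by \eqref{dens}. For larger $m$ one has $A_m\ge\ka\e^{-3}$, while
$\Gamma$ contains all multiples of $\min\Gamma\le2\ka$. We call $\{k_m,l_m\}$ the $m$-th
\emph{cluster}. All other modes, and the mode $l_0$, are identically zero.

\medskip
\emph{Units of stage $n$.} During stage $n\ge1$ we write $\e=\e_n$, $L=L_n$ and $r:=\e^\gamma$. We
divide all frequencies and all $A_m$ by $A_n$, divide $w$ by $\sqrt{A_n}$, and let $t$ denote
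$A_n\theta$. System \eqref{sys} is unchanged, and now
\[
\ka_m=2^{m-n}/\e,\qquad k_m=\ka_m+2^{m-n}d_m,
\]
which defines $d_m$. For $|m-n|\le1$ one has $|d_m-D(2+\chi_m)|\le2$.

A partner is \emph{idle} if $|w_{l_m}|^2\le\e_m^3e^{-m^2}A_m$. At stage $n$ we only consider states
with $|\rho-1|\le1/10$ and
\begin{equation}\label{stand}
\e_me^{-m^2}\lesssim\frac{|w_{k_m}|^2}{A_m}\lesssim
\begin{cases}\delta_{m+1}&m\le n-2,\\ 1&|m-n|\le1,\\ \e_me^{-m^2}&m\ge n+2,\end{cases}
\end{equation}
with constants independent of $D$. All partners are idle, except that $w_{l_{n-1}},w_{l_n}$ may be
$O(1)$. These bounds are closed in Proposition \ref{iter}.

Clusters with $m\ge n-10L$, and their modes, are \emph{live}. The others are \emph{frozen}. By
\eqref{scales},
\begin{equation}\label{sums}
\sum_k|w_k|^2\lesssim1,\qquad \sum_{\rm live}|w_k|^2/k\lesssim\e,\qquad
\sum_{\rm frozen}|w_k|^2\lesssim\e^4 .
\end{equation}
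Since $b=\dot\rho/(6\rho)$, a frozen mode satisfies
\begin{equation}\label{frozen}
\Big|\frac d{dt}\log\big|(\rho^{-1/6}x_k,\rho^{1/6}y_k)\big|\Big|\lesssim k\lesssim\e^5 .
\end{equation}

\subsection{Normal form and superactions}

\begin{lemma}\label{NF}
There is a holomorphic change of variables $(w,\rho)\mapsto(v,\rho_*)$, preserving reality, with
$\rho_*=\rho+O(\e)$ and $v_k=\rho_*^{-1/2}w_k+O(\e|w_k|)$, such that for $k$ in the $m$-th cluster
\begin{equation}\label{nf}
i\dot v_k=kv_k+\tfrac12W_m\bar v_k+O(\e|v_k|),\qquad W_m:=v_{k_m}^2+v_{l_m}^2,\qquad
\dot\rho_*=O(\e^2).
\end{equation}
The remainder is linear in $(v_k,\bar v_k)$, with coefficients $O(\e)$ holomorphic in the state.
\end{lemma}

Let $S_m:=|v_{k_m}|^2+|v_{l_m}|^2$ be the superaction of a cluster. Define the flux
\[
F_m:=-\frac3{4\e\ka_m^2}\Im(W_m^2\overline W_{m+1})
\]
for live $m\ge0$, and $F_m:=0$ otherwise. This is the quintic resonant term of \cite{BH2}, \cite{BH3}
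for the triplet $\ka_m+\ka_m=\ka_{m+1}$.

\begin{lemma}\label{SA}
Write $l=l_n$, $\Delta=\Delta_n$. There are holomorphic functions $I_m$ (for live $m$) and $H$ of the
state, real on real states, with
\[
I_m=2^{n-m}\big(S_m+O(\e S_m)\big),\qquad
H=\Delta|v_l|^2-\big(\Im(v_l\bar v_{k_n})\big)^2+O(\e|v_l|^2).
\]
On an interval of length $T$, real solutions satisfy
\begin{equation}\label{eqI}
[I_m]=\int(F_{m-1}-F_m)\,dt+O\big(\e^2(1+T)\sup I_m\big),
\end{equation}
and real or complex solutions satisfy
\begin{align}
[H]=\Delta\int\Big\{&-3\e\Im(W_{n-1}^2\bar v_l^2)+\frac{3\e}4\Im(W_nv_l^2\overline W_{n+1})\notag\\
&-3\Im(W_n\bar v_l^2)\sum_{{\rm live}\ i\le n-2}\frac{\Re W_i}{\ka_i}\Big\}dt+O(\e^2(1+T)).
\label{eqH}
\end{align}
\end{lemma}

Both lemmas are proved in the Appendix. Next we remove the oscillating part of the flux. For a real
state put
\[
\om_m:=k_m+\tfrac12|v_{k_m}|^2,\qquad \Om_m:=2\om_{m+1}-4\om_m .
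\]
By \eqref{freq} and \eqref{stand}, $\Om_m=4DA_m(\chi_{m+1}-\chi_m)+O(A_m)$ with a constant
independent of $D$. Hence $|\Om_m|\gtrsim A_m$ for $D$ large. For live $m$ define
\[
Z_m:=v_{k_m}^4\bar v_{k_{m+1}}^2,\qquad B_m:=\frac{3\Re Z_m}{4\e\ka_m^2\Om_m},\qquad
\hI_m:=I_m+B_m-B_{m-1},
\]
with $B_m:=0$ otherwise. The \emph{net transfer} from $m$ to $m+1$ over an interval is
$Y_m:=\int F_m\,dt-[B_m]$.

\begin{lemma}\label{net}
For real solutions, $\hI_m=I_m(1+O(\e))$ and
\[
[\hI_m]=Y_{m-1}-Y_m+O\big(\e^2(1+T)\sup I_m\big).
\]
If $|v_{l_j}|\lesssim r|v_{k_j}|$ on the interval for $j=m,m+1$, then
$Y_m=O(\e r^2T\sup I_mI_{m+1})$. This hypothesis holds for idle partners.
\end{lemma}

\begin{proof}
By \eqref{stand}, both $|Z_m|/(\e\ka_m^2)$ and $|Z_m|/(\e\ka_m^2|\Om_m|)$ are $O(\e I_mI_{m+1})$.
With \eqref{eqI} this gives the first two claims. If the partners are small, \eqref{nf} gives
$\dot Z_m=(i\Om_m+O(r^2))Z_m$ and $\dot\Om_m=O(r^2\Om_m)$. Also
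$W_m^2\overline W_{m+1}=Z_m(1+O(r^2))$. Hence $\dot B_m=F_m+O(\e r^2I_mI_{m+1})$.
\end{proof}

\section{Homoclinic excursions}

\subsection{Motion near the main modes}

Write $v_{k_m}=e^{a_m+i\vt_m-ik_mt}$ and $v_{l_m}=z_me^{i\vt_m-ik_mt}$. Let
$\cc:=((a_m,\vt_m)_m,\rho_*)$; differences of such vectors are measured in $\ell^\infty$. For small
partners, \eqref{nf} becomes
\begin{equation}\label{polar}
\begin{gathered}
\dot a_m=O(\e+|z_m|^2),\qquad \dot\vt_m=-\tfrac12e^{2a_m}+O(\e+|z_m|^2),\\
\dot z_m=-i\Delta_mz_m+\tfrac i2e^{2a_m}(z_m-\bar z_m)+O\big((\e+|z_m|^2)|z_m|\big).
\end{gathered}
\end{equation}
In the \emph{free motion} $\cc^f(t)$, the $a_m$ and $\rho_*$ are constant and
$\dot\vt_m=-\frac12e^{2a_m}$. The term $-i\Delta_mz_m$ is a rotation, so an idle partner satisfies
\begin{equation}\label{idle}
\Big|\frac d{dt}\log|z_m|\Big|\lesssim\e+|e^{2a_m}| .
\end{equation}
The same bound holds for every solution of the linear equation of the mode $l_m$ with the given
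coefficient $b(t)$.

At any time, a set $P\subset\{n-1,n\}$ of partners is declared \emph{awake}. For $m\in P$ we require
$2^{n-m}e^{2a_m}$ to be within $o(1)$ of $[0.35,0.65]$, except during the excursions described below.
Put
\[
z_m^\pm:=\sqrt{\Delta_m}\,\Re z_m\mp\sqrt{e^{2a_m}-\Delta_m}\,\Im z_m,\qquad
\lm_m:=\sqrt{\Delta_m(e^{2a_m}-\Delta_m)} .
\]
Then $\lm_m$ is within $o(1)$ of $[0.07,0.3]$, and for $|z_m|\lesssim r$
\begin{equation}\label{hyp}
\dot z_m^\pm=\pm\lm_mz_m^\pm+O(r^2|z_m|).
\end{equation}
We set $\lm_*:=0.05$. In this section we assume that the bounds \eqref{idle} and \eqref{frozen} keep
all other partners below $1/100$ of the idle threshold. This is checked in Proposition \ref{iter}.

We use the following consequence of Cauchy's estimates. A holomorphic map from a ball of a Banach
space into the concentric ball ten times smaller is a contraction of the latter. So it has a unique
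fixed point, which is holomorphic in any parameters. By uniqueness, the fixed points below are real
for real parameters. The next lemma solves a boundary value problem of Shilnikov type \cite{Sh}.

\begin{lemma}\label{pass}
Let $1\le T=t_1-t_0\le r^{-1/2}$. Prescribe $\cc(t_0)$ within distance $r$ of a real point as above,
the idle partners at $t_0$, and
\[
z_m^-(t_0)=\alpha_m^-,\qquad z_m^+(t_1)=\alpha_m^+,\qquad |\alpha_m^\pm|\lesssim r\qquad(m\in P).
\]
There is a unique solution on $[t_0,t_1]$ with these data and $|z_m|\lesssim r$. It is holomorphic in
the data, and
\begin{gather}
|z_m^+(t_0)|\lesssim r^2|\alpha_m^-|+e^{-\lm_*T}|\alpha_m^+|,\qquad
|z_m^-(t_1)|\lesssim r^2|\alpha_m^+|+e^{-\lm_*T}|\alpha_m^-|,\label{ends}\\
|\cc(t)-\cc^f(t)|\lesssim T^2\big(\e+\max|\alpha_m^\pm|^2\big).\label{free}
\end{gather}
\end{lemma}

\begin{proof}
Integrate the equations for $\cc$ and $z_m^-$ forward from $t_0$, and that for $z_m^+$ backward:
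\[
z_m^+(t)=e^{-\int_t^{t_1}\lm_m}\alpha_m^++\int_t^{t_1}e^{-\int_t^{t'}\lm_m}\,O(r^2|z_m(t')|)\,dt' .
\]
For idle partners, solve their linear equations with the coefficients given by the trial function.
Consider the ball where
\[
|a_m-a_m^f|,\ |\rho_*-\rho_*^f|<C_1^3Tr^2,\qquad |\vt_m-\vt_m^f|<C_1^4T^2r^2,\qquad
|z_m^\pm|<C_1r\quad(m\in P),
\]
and the other partners are idle. For $C_1$ large and $\e$ small, the resulting holomorphic map sends
this ball into the ball ten times smaller. This gives the solution.

The real part of $\lm_m$ exceeds $\lm_*+0.01$. So the same integral equations, in a weighted sup
norm, give
\[
|z_m(t)|\lesssim|\alpha_m^-|e^{-\lm_*(t-t_0)}+|\alpha_m^+|e^{-\lm_*(t_1-t)}.
\]
Inserting this bound into the integral equations yields \eqref{ends} and \eqref{free}.
\end{proof}

\subsection{Families of solutions}

Let $K_m:=\exp(\e_m^{-1-\beta})$. The initial values of the main modes are fixed in
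Section \ref{sec:iter}. Those of the partners are
\begin{equation}\label{param}
(x_{l_m},y_{l_m})(0)=\sqrt{A_m}\,K_m^{-2}p_m,\qquad p_m\in\C^2,\quad|p_m|<1,\quad m\ge1,
\end{equation}
and $\rho(0)$ is given by \eqref{constr}.

A \emph{sheet} at time $t_0$, with awake set $P$, \emph{radii} $\nu_m\le\e$ $(m\in P)$ and
\emph{width} $\varpi$, is a holomorphic family of such solutions, defined up to time $t_0$, with the
following properties. Its parameters are $\zeta\in\C^P$ with $|\zeta_m|<1$, and the sequence $p$ of
the initial values $p_m$ of the partners that have not yet been awake, with
$\|p\|_{\ell^\infty}<\varpi$. Real parameters give real solutions. At time $t_0$,
\begin{equation}\label{sheet}
|z_m^+-\nu_m\zeta_m|\le r\nu_m,\qquad |z_m^-|\le\nu_m\quad(m\in P),\qquad
|\cc(\zeta,p)-\cc(0,0)|\le\e^{1/3}.
\end{equation}
The member $(\zeta,p)=(0,0)$ is the \emph{base}. A \emph{subsheet} is a sheet at a later time whose
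members continue members of the given one, real members continuing real members.

\subsection{One excursion}

Put $v=e^{ik_nt}v_{k_n}$, $q=e^{ik_nt}v_{l_n}$ and $\Delta=\Delta_n$. Without the remainder,
\eqref{nf} reads
\begin{equation}\label{model}
i\dot v=\tfrac12(v^2+q^2)\bar v,\qquad i\dot q=\Delta q+\tfrac12(v^2+q^2)\bar q .
\end{equation}
It has the first integrals $S_n$ and $\Delta|q|^2-(\Im(q\bar v))^2=z_n^+z_n^-$. For $I>\Delta$ let
\[
\lm=\sqrt{\Delta(I-\Delta)},\qquad \mu=2\Delta-I,\qquad
\mathsf T=\tanh\lm(t-\s),\qquad \mathsf S=\operatorname{sech}\lm(t-\s).
\]
Substitution shows that, for any constants $\psi,\s$,
\begin{equation}\label{homo}
v=e^{i(\psi-It)/2}\big(\sqrt\Delta+i\sqrt{I-\Delta}\,\mathsf T\big),\qquad
q=ie^{i(\psi-It)/2}\sqrt{I-\Delta}\,\mathsf S
\end{equation}
solves \eqref{model}, with $S_n=I$ and $z_n^+z_n^-=0$. On its incoming tail $z_n^-=0$, and on its
outgoing tail $z_n^+=0$.

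Consider a sheet at time $t_0$ with $P=\{n\}$ and $\nu_n=\e$. In the rest of this subsection
$\om_m$, $\Om_m$ and $I_m$ are the values for its base at $t_0$. We identify $I_m$ with
$2^{n-m}|v_{k_m}|^2$, which costs a relative error $O(\e)$. Let $I=I_n$ and $g_m:=d_m+I_m/2$. Then
\begin{equation}\label{Om}
\Om_{n-1}=2(g_n-g_{n-1}),\qquad \Om_n=4(g_{n+1}-g_n).
\end{equation}
In the \emph{model excursion} centred at $\s$, the clusters $m\ne n$ follow the free motion of the
base. Cluster $n$ follows \eqref{homo}, with $\psi$ chosen to match that free motion as
$t\to-\infty$. Thus, with real constants $\psi_m$ independent of $\s$,
\[
W_m=2^{m-n}I_me^{i\psi_m-2i\om_mt}\ \ (m\ne n),\qquad
(W_n,v_{l_n}^2)=e^{i\psi_n-2i\om_nt}\big(\mu+2i\lm\mathsf T,\,-(I-\Delta)\mathsf S^2\big).
\]
Let $\ph_m(\s):=\Om_m\s+2\psi_m-\psi_{m+1}$, and define
\begin{align}
\Theta_{n-1}(\s)&:=-\frac{3\pi I_{n-1}^2\sin\ph_{n-1}(\s)}{2\sinh(\pi\Om_{n-1}/2\lm)},\qquad
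\Theta_n(\s):=-\frac{6\pi I_{n+1}(\Om_n-\mu)\sin\ph_n(\s)}{\sinh(\pi\Om_n/2\lm)},\label{kick}\\
\mG(\s)&:=\sum_{{\rm live}\ i\le n-2}\frac{12\pi I_i\,\om_i^2}{\sinh(\pi\om_i/\lm)}
\sin(2\om_i\s-\psi_i),\label{trail}\\
\mM(\s)&:=(g_n-g_{n-1})\Theta_{n-1}(\s)+(g_{n+1}-g_n)\Theta_n(\s)+\mG(\s).\label{mel}
\end{align}

\begin{lemma}\label{integrals}
Along the model excursion, over the whole time axis, $Y_{n-1}=\e\Theta_{n-1}(\s)$ and
$Y_n=\e\Theta_n(\s)$. The integral term in \eqref{eqH} equals $-\e\mM(\s)$, also for complex $\s$
within distance $1$ of $\R$.
\end{lemma}

\begin{proof}
Write $\mathrm{sh}=\sinh(\pi\Om/2\lm)$ and $\mathcal F(f)=\int_\R e^{i\Om(t-\s)}f\,dt$. One has
$\mathcal F(\mathsf S^2)=\pi\Om/(\lm^2\mathrm{sh})$. Subtracting $[B_m]$ amounts to integrating by
parts once and dropping the boundary terms. With this convention $\mathcal F(1)=0$ and
$\mathcal F(\mathsf T)=i\pi/(\lm\,\mathrm{sh})$. Therefore
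\[
\mathcal F(\mu-2i\lm\mathsf T)=\frac{2\pi}{\mathrm{sh}},\qquad
\mathcal F\big((\mu+2i\lm\mathsf T)^2\big)=\frac{4\pi(\Om-\mu)}{\mathrm{sh}},\qquad
\mathcal F\big(\mathsf S^2(\mu+2i\lm\mathsf T)\big)=\frac{\pi\Om(\mu-\Om)}{\lm^2\mathrm{sh}} .
\]
The fluxes are
\[
F_{n-1}=-\tfrac34\e I_{n-1}^2\Im\big(e^{i\ph_{n-1}(t)}(\mu-2i\lm\mathsf T)\big),\qquad
F_n=-\tfrac32\e I_{n+1}\Im\big(e^{i\ph_n(t)}(\mu+2i\lm\mathsf T)^2\big),
\]
which gives \eqref{kick}. The three terms of \eqref{eqH}, multiplied by $\Delta$, are
\[
\tfrac34\e I_{n-1}^2\lm^2\mathsf S^2\sin\ph_{n-1}(t),\qquad
-\tfrac32\e I_{n+1}\lm^2\Im\big(e^{i\ph_n(t)}\mathsf S^2(\mu+2i\lm\mathsf T)\big),
\]
\[
-3\e\lm^2(\mathsf S^2)'\sum_iI_i\cos(2\om_it-\psi_i).
\]
Their integrals are $-\frac12\e\Om_{n-1}\Theta_{n-1}$, $-\frac14\e\Om_n\Theta_n$ and $-\e\mG$. Now
use \eqref{Om}. The identity extends to complex $\s$ because the poles of $\mathsf S$ are at distance
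$\pi/2\lm>5$ from $\s$.
\end{proof}

\begin{proposition}\label{cycle}
Take a sheet at time $t_0$ with $P=\{n\}$, $\nu_n=\e$ and width $\varpi$. Suppose that
$\s_*\in[t_0+L^2,t_0+2L^2]$ satisfies $\mM(\s_*)=0$ and $|\mM'(\s_*)|\gtrsim1$. Then there is a
subsheet at a time $t_3\le t_0+4L^2$, with $P=\{n\}$, $\nu_n=\e$ and width $\e^{1/3}\varpi$. It
satisfies \eqref{sheet} with the right-hand sides multiplied by $o(1)$. Over $[t_0,t_3]$, its real
members satisfy
\begin{equation}\label{gain}
Y_{n-1}=\e\Theta_{n-1}(\s_*)+O(\e rI_{n-1}),\qquad Y_n=\e\Theta_n(\s_*)+O(\e rI_{n+1}).
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $n$ from $z$. Let $t_{1,2}:=\s_*\mp\lm^{-1}\log(1/r)$ and $t_3:=t_2+L^2$. Let $\s$
be complex, $|\s-\s_*|<1$.

\emph{Departure.} Apply Lemma \ref{pass} on $[t_0,t_1]$. Take $\cc$, $z^-$ and the idle partners from
the member $(\zeta,p)$ of the sheet. Take $z^+(t_1)$ from the model excursion centred at $\s$; its
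size is $\asymp r$. By \eqref{ends}, this solution has $z^+(t_0)=O(r^2\e)$. By \eqref{sheet} and
Rouch\'e's theorem, there is exactly one $\zeta=\zeta(\s,p)$ for which it continues the member
$(\zeta,p)$. We now use $(\s,p)$ as parameters.

\emph{Excursion.} The two first integrals of \eqref{model} have derivative $O(\e)$ along true
solutions. So at time $t_1$ one has $S_n=I+O(\e^{1/3})$ and $z^-=O(\e L^2/r)$. Hence cluster $n$ is
within $O(\e^{1/3})$ of a solution \eqref{homo} centred at $\s$. By \eqref{free}, the phase $\psi$ of
that solution differs from the phase of the model excursion by $O(L^4r^2)$.

The interval $[t_1,t_2]$ has length $O(\gamma L)$. We fix $\gamma$ so small that, by Gronwall's
inequality, the distance from \eqref{homo} stays below $\e^{1/4}$ on it. The other main modes obey
\eqref{polar}, so they follow the free motion of the base with relative error $O(L^2\e^{1/3})$. In
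particular, at time $t_2$ one has $|z^-|\asymp r$ and $|z^+|\lesssim\e^{1/4}\le r^3$, and $\cc$ is
within $O(L^4r^2)$ of a fixed real point.

We have $H(t_0)=O(\e^2)$. The integrand in \eqref{eqH} is $O(\e r^2)$ on $[t_0,t_1]$. On $[t_1,t_2]$
we replace it by its value on the model excursion, whose tails contribute $O(\e r^2)$. By
Lemma \ref{integrals},
\begin{equation}\label{H2}
H(t_2)=-\e\mM(\s)+O(\e r).
\end{equation}

\emph{Return.} Apply Lemma \ref{pass} on $[t_2,t_3]$. Take $\cc$, $z^-$ and the idle partners from the
state just obtained, and prescribe $z^+(t_3)=\e^{2/3}\zeta'$ with $|\zeta'|<1$. Denote this auxiliary
solution by a tilde. By \eqref{ends}, $\tilde z^+(t_2)=O(r^3)$ and $\tilde H(t_3)=O(\e^{4/3})$. By
\eqref{eqH}, $\tilde H(t_2)=O(\e r)$.

The two states at $t_2$ differ only in $z^+$. Since $H=z^+z^-+O(\e|z|^2)$, Cauchy's estimate gives
$\pa H/\pa z^+=z^-(1+O(\e))$ for $|z^+|\le r^2$. So $H$ is injective in $z^+$ there, and the two
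states coincide if and only if $H(t_2)=\tilde H(t_2)$. By \eqref{H2}, this equation has the form
\[
\mM(\s)=\mathcal R(\s,\zeta',p),\qquad \mathcal R\text{ holomorphic},\quad \mathcal R=O(r).
\]
The function $\mM$ is $O(1)$ on the disc and $|\mM'(\s_*)|\gtrsim1$. By Rouch\'e's theorem there is a
unique root $\s=\s_*+O(r)$. It is holomorphic in $(\zeta',p)$ and real for real parameters.

We have obtained a family of true solutions with parameters $(\zeta',p)$. By \eqref{free},
$\cc(t_3)$ varies by $o(1)$ in this family. Shrink the ball of parameters by the factor $\e^{1/3}$.
By Schwarz's lemma the variation becomes $o(\e^{1/3})$. The radius of $z^+(t_3)$ becomes $\e$, and
$z^-(t_3)=o(\e)$ by \eqref{ends}. This is the required subsheet.

Finally, \eqref{gain} follows from Lemma \ref{net} on $[t_0,t_1]$ and $[t_2,t_3]$, from the comparison
with the model on $[t_1,t_2]$, and from Lemma \ref{integrals}.
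\end{proof}

\subsection{Change of partner}

The next lemma wakes the partner $n$ and makes the partner $n-1$ exponentially small. The equation of
the mode $l_n$ is linear once $b$ is given. So, for a member of a sheet at the beginning of stage $n$,
\begin{equation}\label{transfer}
(z_n^+,z_n^-)=K_n^{-2}\,\mathsf M(\zeta,p)\,p_n,
\end{equation}
where $\mathsf M$ is a holomorphic $2\times2$ matrix, real for real parameters.

\begin{lemma}\label{hand}
Take a sheet with $P=\{n-1\}$ (or $P=\emptyset$ if $n=1$) and width $\varpi\ge K_n^{-4n}$. Assume that
$\|\mathsf M^{\pm1}\|\le K_n$ and that the base has $I_{n-1},I_n\in[0.39,0.61]$. Then, after a time
$\ell\asymp\e^{-1-2\beta}$, there is a subsheet with $P=\{n\}$, $\nu_n=\e$ and width
$\varpi K_n^{-3}r^{\lceil1/\e\rceil}$, on which $|z_{n-1}|\le e^{-\lm_*\ell/2}$. During this time both
partners are $O(\e)$.
\end{lemma}

\begin{proof}
Write $K=K_n$. Introduce a new parameter $\zeta_n$ by
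\[
p_n=\varpi K^{-4}\,\mathsf M(\zeta,0)^{-1}(\zeta_n,0),
\]
and restrict the other $p_m$ to $|p_m|<\varpi K^{-3}$. By Schwarz's lemma,
$\mathsf M(\zeta,p)\mathsf M(\zeta,0)^{-1}=\mathrm{Id}+O(K^{-1})$. So we have a sheet with $n$ added to
$P$, with $\nu_n=\varpi K^{-6}$ and width $\varpi K^{-3}$.

Let $T=\e^{-2\beta}\le r^{-1/2}$. We claim that after time $T$ there is a subsheet with radii
\[
\nu_{n-1}'=e^{-\lm_*T/2}\nu_{n-1},\qquad \nu_n'=\min\{\e,\,e^{\lm_*T/2}\nu_n\},
\]
and with the width multiplied by $r$. Apply Lemma \ref{pass} with $\alpha_m^+=\nu_m'\zeta_m'$, taking
the other data from the member $(\zeta,p)$. By \eqref{ends}, the resulting solution has
$|\tilde z_m^+(t_0)|\le r\nu_m$ and $|\tilde z_m^-(t_0+T)|\le\nu_m'$. The map
\[
\zeta_m\mapsto\zeta_m+\big(\tilde z_m^+(t_0)-z_m^+(\zeta,p)\big)/\nu_m\qquad(m\in P)
\]
sends the unit polydisc into the polydisc of radius $2r$. At its fixed point, the solution continues
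the member $(\zeta,p)$. Shrink the ball of $p$ by the factor $r$. By Schwarz's lemma $\cc(t_0)$ is
then within $2r\e^{1/3}$ of the base. By \eqref{free}, $\cc(t_0+T)$ varies by
$O(Tr\e^{1/3}+T^2\e)=o(\e^{1/3})$. This proves the claim.

Repeat this step $\lceil1/\e\rceil$ times. By Lemma \ref{net}, along real members all $I_m$ change by a
factor $1+O(\e r^2\ell)=1+O(r)$, so the hypotheses persist. Initially
$\log(1/\nu_n)\lesssim L^4\e^{-1-\beta}=o(\ell)$, so $\nu_n$ reaches $\e$. At the end set
$\zeta_{n-1}=0$.
\end{proof}

\section{The cascade}

\subsection{Choice of the excursion times}

At stage $n$ we follow the two quantities
\[
E:=\sum_{|m-n|\le1}\hI_m,\qquad h:=\sum_{|m-n|\le1}\big(d_m\hI_m+\tfrac14\hI_m^2\big).
\]
The first is almost conserved, by Lemma \ref{net}. By \eqref{mel}, \eqref{gain} and $\mM(\s_*)=0$, one
application of Proposition \ref{cycle} changes the second by
\begin{equation}\label{drift}
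[h]=-\e\,\mG(\s_*)+O(\e r).
\end{equation}
We call stage $n$ \emph{early} if $2^n\e_n<1$, and \emph{late} otherwise.

\begin{lemma}\label{choice}
There is a universal $D$ with the following property. Suppose that the base of a sheet as in
Proposition \ref{cycle} satisfies $|E-1|\le1/D$, $|h-2D|\le1$, and $I_i/\delta_{i+1}\in[1/4,4]$ for
live $i\le n-2$. Then $I_n\in[0.4,0.6]$, and there is a $\s_*$ as in that proposition such that:
\begin{itemize}
\item[(a)] $\Theta_n(\s_*)\gtrsim I_{n+1}$ if $I_{n-1}\ge1/10$, and
$\Theta_{n-1}(\s_*)\gtrsim I_{n-1}^2$ if $I_{n+1}\ge1/10$;
\item[(b)] in a late stage, $|\mG(\s_*)|\gtrsim\delta_n/L$, and the sign of $\mG(\s_*)$ can be
prescribed.
\end{itemize}
\end{lemma}

\begin{proof}
The bounds on $E$ and $h$ alone give $\sum_{|m-n|\le1}\chi_mI_m=O(1/D)$, with a constant independent
of $D$. The $\chi_m$ alternate in sign and have modulus $1$ or $\sqrt2$. So $I_n$ is within $O(1/D)$
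of $[\sqrt2-1,2-\sqrt2]\subset(0.4,0.6)$.

\emph{The trail.} One always has $\|\mG\|_{C^1}=o(1)$. In a late stage there is a live $i\le n-2$
with $\ka_i\in(1/2,1]$, and $n-i\lesssim L$. Let $\delta':=(i+2)L^{-7}\gtrsim\delta_n/L$. The $j$-th
coefficient in \eqref{trail} is $O(2^{j-i}\delta')$ for $j<i$, is $\asymp\delta'$ for $j=i$, and is
$O(4^{i-j}\delta')$ for $j>i$. Hence $|\mG'|\lesssim\delta'$. On an interval of length $T_1$, the
average of
\[
\mG(\s)\big(1\pm\sin(2\om_i\s-\psi_i)\big)
\]
is $\pm\frac12$ times the $i$-th coefficient, up to $O(\delta'T_1^{-1}\log T_1)$. So, for either
sign, $[t_0+L^2,t_0+2L^2]$ contains an interval $\mathcal I$ of length $c_0$ on which
$\pm\mG\gtrsim\delta'$. All these constants, including $c_0>0$, are independent of $D$. In an early
stage let $\mathcal I$ be any subinterval of length $c_0$.

\emph{The two phases.} The numbers $g_n-g_{n-1}$ and $g_{n+1}-g_n$ have opposite signs, and
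$|\Om_n|>|\mu|+1$. Let $\phi_1,\phi_2$ be the phases $\ph_{n-1},\ph_n$, shifted by $\pi$ if necessary
so that $\Theta_{n-1},\Theta_n$ are positive multiples of $\sin\phi_1,\sin\phi_2$. Then
\[
\mM=\pm\mM_0+\mG,\qquad \mM_0=\alpha_1\sin\phi_1-\alpha_2\sin\phi_2,\qquad
\alpha_1\asymp I_{n-1}^2,\quad \alpha_2\asymp I_{n+1}.
\]
Note that $\alpha:=\max\{\alpha_1,\alpha_2\}\gtrsim1$. Choose a point $\phi^*$ of the two-torus where
$\mM_0=0$, both sines lie in $[0,1/2]$, and the sine with the smaller coefficient equals $1/2$. Choose
the signs of the two cosines so that both terms of $d\mM_0/d\s$ are positive. In the
$\frac1{10}$-neighbourhood of $\phi^*$ one then has $d\mM_0/d\s\ge D\alpha$.

The phases move with constant velocity
\[
D\big(2(\chi_n-\chi_{n-1}),\,4(\chi_{n+1}-\chi_n)\big)+O(1),
\]
where $O(1)$ is independent of $D$. The four possible leading directions are irrational. So, given a
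small $\eta>0$, for $D$ large the phases pass within $\eta$ of $\phi^*$ at some time in the middle
third of $\mathcal I$. At that time $|\mM_0|\le2\eta\alpha$. Since $\|\mG\|_{C^1}=o(1)$, the function
$\mM$ has a zero $\s_*\in\mathcal I$ within distance $3\eta/D$, with $|\mM'(\s_*)|\gtrsim1$. The
phases at $\s_*$ are within $C\eta$ of $\phi^*$, with $C$ independent of $D$. We fix $\eta$ small,
and then $D$. This proves (b).

At $\s_*$, the sine with the smaller coefficient is at least $1/4$, and
$\alpha_1\sin\phi_1=\alpha_2\sin\phi_2+o(1)$. Hence $\sin\phi_2\gtrsim1$ whenever $\alpha_1\gtrsim1$,
and $\sin\phi_1\gtrsim1$ whenever $\alpha_2\gtrsim1$. This is (a).
\end{proof}

\subsection{Iteration}\label{sec:iter}

We choose the $w_{k_m}(0)$ real and positive. For $m\ge2$ let $|w_{k_m}(0)|^2=\e_me^{-m^2}A_m$. For
$m=0,1$, in the units of stage $1$, let $|w_{k_m}(0)|^2=2^{m-1}I_m^0$, where
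\[
I_0^0+I_1^0=1,\qquad \sum_{m=0,1}\big(d_mI_m^0+\tfrac14(I_m^0)^2\big)=2D .
\]
Such numbers exist because $d_0=3D+O(1)$ and $d_1=D+O(1)$. With \eqref{param}, these data form a sheet
at time $0$, with $P=\emptyset$ and width $1$.

\begin{proposition}\label{iter}
There is a nested sequence of sheets, one at the beginning of each stage $n\ge1$, satisfying the
hypotheses of Lemma \ref{hand}. Their real members satisfy, at that time,
\begin{equation}\label{ind}
E=1+O(r),\qquad |h-2D|\le\tfrac14,\qquad \rho=1+o(1),
\end{equation}
and $|w_{k_m}|^2/A_m$ is within a factor $2$ of $\delta_{m+1}$ for $m\le n-2$, and of $\e_me^{-m^2}$
for $m\ge n+1$. Stage $n$ lasts $O(\e^{-1-2\beta})$ in its own units. Throughout it, real members of
the later sheets have $I_n\ge0.39$.
\end{proposition}

\begin{proof}
The statement holds at the beginning of stage $1$. Assume it up to the beginning of stage $n$. Apply
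Lemma \ref{hand}. Then apply Proposition \ref{cycle} repeatedly, with $\s_*$ given by
Lemma \ref{choice}. In a late stage we give $\mG(\s_*)$ the sign that $h-2D$ has for the base. We stop
as soon as the base satisfies
\begin{equation}\label{stop}
\hI_n+\hI_{n+1}\ge e^{-\delta_n}.
\end{equation}
A real member of a sheet belongs to all earlier sheets. So it obeys \eqref{gain} at every earlier
excursion, and it is within $\e^{1/3}$ of each earlier base at the corresponding time. Steps 1--4 below
apply to every initial segment of the procedure. They show that all hypotheses persist until it stops.

\emph{Step 1: passive modes.} In a time $O(\e^{-1-2\beta})$, Lemma \ref{net} shows that $E$ and the live
$I_m$ with $|m-n|\ge2$ change by a factor $1+O(r)$. Also $\rho_*$ changes by $O(r)$. By
\eqref{scales}, $\sum_n\e_n^\gamma=o(1)$. Together with \eqref{frozen}, this preserves the bounds on
$\rho$ and on the passive main modes through all stages.

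\emph{Step 2: progress.} One has $I_{n-1}+I_{n+1}\ge0.39$. While $\hI_{n+1}\le1/4$, each excursion
multiplies $\hI_{n+1}$ by at least $1+c\e$, by \eqref{gain} and Lemma \ref{choice}(a). So after
$O(\e^{-1}(L+n^2))$ excursions $\hI_{n+1}$ exceeds $1/4$, and then it stays above $1/5$. From then on,
as long as $\hI_{n-1}\ge\delta_n/2$, each excursion increases $1/\hI_{n-1}$ by at least $c\e$. No
excursion changes $1/\hI_{n-1}$ by more than $C\e$. Since $E=1+O(r)$, the procedure stops with
$\hI_{n-1}=\delta_n(1+o(1))$. The number $\mathcal N$ of excursions satisfies
\begin{equation}\label{count}
\delta_n^{-1}\lesssim\e\mathcal N\lesssim L+n^2+\delta_n^{-1}\lesssim L^8 .
\end{equation}
Altogether they last $O(\e^{-1}L^{10})$.

\emph{Step 3: balance.} During Lemma \ref{hand}, $h$ changes by $O(r)$. When we pass to the units of
stage $n+1$, the $d_m$ and $\hI_m$ are multiplied by $e^{\delta_n}+O(\e)$ and the index $n-1$ is
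dropped. This changes $h$ by $O(\delta_n)$.

In an early stage one has $n\lesssim L\asymp L_0$ and $\om_i\ge2^{i-n}/\e>1$. So
$|\mG|\lesssim2^n\e L^{-7}$, while $\e\mathcal N\lesssim L^7/(n+1)$. By \eqref{drift}, the total change
of $h$ over all early stages is
\[
\lesssim\sum_{2^n\e_n<1}\Big(\frac{2^n\e_n}{n+1}+\delta_n+\e_n^\gamma L_n^8\Big)\lesssim\frac1{L_0}.
\]
In a late stage, each excursion moves $h$ towards $2D$ by at least $c\e\delta_n/L$, unless
$|h-2D|\le r$. By \eqref{count}, over the stage $|h-2D|$ either decreases by $c/L$ or ends below $2r$.
Since $\delta_n\le L^{-3}$, the bound on $h$ in \eqref{ind} holds again at stage $n+1$, and
$|h-2D|\le1/2$ in between.

\emph{Step 4: idle partners.} We use \eqref{idle}, which holds also for complex members. Consider the
partner $m$ before stage $m$. Until the excursions of stage $m-1$ begin, its growth rate in stage $j$
is $O(\e_j)$. This contributes $O(m\e_m^{-2\beta})$ to the logarithm of its size. Those excursions
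contribute $O(\e_m^{-1}L_m^{10})$. Both terms are $o(\log K_m)$. Hence
$\|\mathsf M^{\pm1}\|\le K_m$ in \eqref{transfer}, and $|w_{l_m}|^2\le A_mK_m^{-2}$ before stage $m$.
This is far below the idle threshold, because $m^2\le L_m^8$.

Now consider the partner $n-1$ after Lemma \ref{hand} has reduced it to $e^{-\lm_*\ell/2}$. The
excursions of stage $n$ contribute $O(\e^{-1}L^{10})=o(\ell)$ to its logarithm. It stays live for
$O(L)$ further stages $j$. Each of them lasts $O(\ell)$, with growth rate $O(\e+2^{n-j}\delta_n)$.
Their total contribution is again $o(\ell)$. Afterwards \eqref{frozen} applies. So this partner stays
far below the idle threshold at all later times.

\emph{Step 5: the next stage.} The stage divides the width by
$K_n^3r^{-\lceil1/\e\rceil}\e^{-\mathcal N/3}\le K_n^4$. So the new width is at least
$K_{n+1}^{-4(n+1)}$. In the coordinates of stage $n+1$, the vector $\cc$ changes by a constant plus
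$O(\e)$. The pair $(z_n^+,z_n^-)$ is multiplied by a constant close to $1/2$, with relative error
$O(\e)$. By the margin in Proposition \ref{cycle}, we still have a sheet. The stopping rule
\eqref{stop} gives $E=1+O(\e^{1/3})$ in the new units. The range of the two active superactions
follows from \eqref{ind}, as in Lemma \ref{choice}. Steps 1 and 2 give the remaining bounds, and
\eqref{stand}.
\end{proof}

\subsection{Return to the Kirchhoff equation}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{quant}}}]
We go back to the original units, with $\e=\e_0$. Let $\theta_n$ be the time at which stage $n$
begins. By Proposition \ref{iter},
\[
\theta_\infty:=\lim\theta_n\lesssim\sum_n\ka_n^{-1}\e_n^{-2-2\beta}\lesssim\ka^{-1}\e^{-2-2\beta}.
\]
Consider the bases of the sheets. Along a subsequence, each of their parameters $p_m$ in
\eqref{param} converges. Their initial data then converge in $\ell^2$ with any polynomial weight. On
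each interval $[0,\theta_n]$ these solutions are uniformly bounded in $\ell^2$, where the nonlinearity
of \eqref{sys} is Lipschitz on bounded sets. So they converge to a real solution on
$[0,\theta_\infty)$, which satisfies \eqref{constr}. Since $|\frac d{d\theta}|w_k||\le|b||w_k|$, all
weighted norms are locally bounded.

This gives a $C^\infty$ solution $u$ of \eqref{K} on $[0,T)$, where
\[
T=\int_0^{\theta_\infty}c^{-1}d\theta\le\theta_\infty\le\ka^{-1}\e^{-2-3\beta}.
\]
Since $c=1+o(1)$, one has $\|u\|_s^2\asymp\sum_kk^{2s-3}|w_k|^2$. The choice of the initial data gives
\eqref{size}. Throughout stage $n$ one has $|w_{k_n}|^2+|w_{l_n}|^2\ge A_n/4$, and therefore
\[
\|u\|_s^2\gtrsim\ka_n^{2s-2}\e_n=\ka^{2s-2}\,4^{n(s-1)}e^{-L_n}.
\]
By \eqref{scales}, the right-hand side tends to infinity for every $s>1$.
\end{proof}

\section{Appendix. Derivation of the effective equations}

We write $j\sim k$ if the two modes belong to the same cluster. Otherwise
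$|j-k|\gtrsim\max\{j,k\}$. In this appendix, sums run over live modes or live clusters.

\subsection{Normal form}

\begin{proof}[Proof of Lemma \ref{NF}]
Let $f:=\sum\Re w_j^2/j$ and $G:=\sum|w_j|^2/j$. By \eqref{sums} both are $O(\e)$. By \eqref{sys},
\[
\dot f=2J+2bG+O(\e^4),\qquad \dot G=2bf .
\]
Set $\rho_*:=\rho-3f+3Gf/\rho$. The terms $6J$ and $6bG$ cancel in its derivative, so
$\dot\rho_*=O(\e^2)$. Define
\[
\sqrt{\rho_*}\,v_k:=w_k+\frac{\bar w_k}{4\rho_*}
\Big(\sum_{j\not\sim k}\frac{w_j^2}{k-j}-\sum_j\frac{\bar w_j^2}{k+j}\Big).
\]
The bracket is $O(\e)$, uniformly in $k$. So this map has a holomorphic inverse, by contraction.

In the equation for $w_k$ we have $b=(2i\rho_*)^{-1}\sum(w_j^2-\bar w_j^2)+O(\e)$. Moreover, up to
$O(|w_j|^2|w_k|)$,
\[
(\pa_t+ik)(w_j^2\bar w_k)=2i(k-j)w_j^2\bar w_k,\qquad
(\pa_t+ik)(\bar w_j^2\bar w_k)=2i(k+j)\bar w_j^2\bar w_k .
\]
Thus the correction removes all cubic terms except $w_j^2\bar w_k$ with $j\sim k$. The remainder is
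$O(\e|w_k|)$, by \eqref{sums}. For a frozen cluster $W_m=O(\e^4)$, so \eqref{nf} holds as well.
\end{proof}

\subsection{Quartic correctors and quintic terms}

\begin{proof}[Proof of Lemma \ref{SA}]
For a live mode $k$ define
\[
Q_k:=\frac{2x_k^2y_k^2}k-2\sum_{j\ne k}
\frac{j(x_k^2y_j^2+y_k^2x_j^2)-2k\,x_ky_kx_jy_j}{k^2-j^2}.
\]
We have $\dot x_k=ky_k+bx_k$ and $\dot y_k=-kx_k-by_k$. Each monomial of $Q_k$ has equal degrees in
$x$ and $y$, so the terms with $b$ cancel in $\dot Q_k$. The derivative of the $j$-th numerator is
$2(k^2-j^2)(x_k^2-y_k^2)x_jy_j$. This gives the exact identity
\begin{equation}\label{Qdot}
\dot Q_k=-2\Re w_k^2\sum_j\Im w_j^2 .
\end{equation}
If $j$ is the other mode in the cluster of $k$, then
\[
Q_k=-\frac{(x_ky_j-y_kx_j)^2}{k-j}+O(\e|w_k|^2).
\]
Put
\[
N_k:=\frac{|w_k|^2}{\rho_*}+\frac{Q_k}{\rho_*^2},\qquad
I_m:=2^{n-m}(N_{k_m}+N_{l_m}),\qquad H:=\Delta_nN_{l_n}.
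\]
The small denominators cancel in $I_m$, and $\Delta_n\asymp1$. So $I_m$ and $H$ have the stated
expansions.

The next formula is used for $k=l_n$, or summed over the two modes $k$ of a cluster $m$. By
\eqref{Qdot}, by $\pa_t|w_k|^2=2b\Re w_k^2$ and by $\rho-\rho_*=3f+O(\e^2)$,
\begin{equation}\label{Ndot}
\dot N_k=-6\sum_{i,j}\ka_i^{-1}\Re W_i\,\Im W_j\,\Re v_k^2+O(\e^2|v_k|^2),
\end{equation}
where $i,j$ now label clusters. Expand each product into monomials $\Pi$. A monomial has size
$\Sigma:=\ka_i^{-1}S_iS_j|v_k|^2$ and frequency $\om=\pm\ka_i\pm\ka_j\pm\ka_m$. Let $\ka_{\max}$ be
the largest of $\ka_i,\ka_j,\ka_m$. By \eqref{nf} and \eqref{freq},
\[
\dot\Pi=2i\om\Pi+O\big((1+\e\ka_{\max})\Sigma\big).
\]
We use $\sum S_j\lesssim1$ and $\sum S_j/\ka_j\lesssim\e$. Integration by parts shows that the monomials
with $|\om|\ge\ka_{\max}/4$ contribute $O(\e^2(1+T)\sup|v_k|^2)$ in total.

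The $\ka_i$ are dyadic. So if $0<|\om|<\ka_{\max}/4$, two terms of $\om$ cancel and the third is
smaller. There are three cases.
\begin{itemize}
\item The terms $i$ and $m$ cancel. Then $|\om|=\ka_j$, and integration by parts gives the same bound,
because $(1+\e\ka_m)S_m/\ka_m\lesssim\e$.
\item The terms $i$ and $j$ cancel. These monomials sum to zero, because
$\Re W_i\Im W_i=\frac12\Im W_i^2$.
\item The terms $j$ and $m$ cancel. Up to monomials already treated, they give
\[
-3\Im(W_m\bar v_k^2)\sum_{i\le m-2}\ka_i^{-1}\Re W_i .
\]
This vanishes when summed over the cluster $m$.
\end{itemize}
It remains to treat $\om=0$. Then $(i,j)$ is $(m-1,m-1)$, $(m+1,m)$ or $(m,m+1)$, and the monomials add
up to
\[
-\frac3{2\ka_{m-1}}\Im(W_{m-1}^2\bar v_k^2)
+\Big(\frac3{2\ka_m}-\frac3{2\ka_{m+1}}\Big)\Im(W_mv_k^2\overline W_{m+1}).
\]
Summing over the cluster and dividing by $\e\ka_m=2^{m-n}$ gives \eqref{eqI}. Taking $k=l_n$ and
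$\ka_n=1/\e$ gives \eqref{eqH}.
\end{proof}

\end{document}
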